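\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\dmax}{d_{\max}}
\newcommand{\hmax}{h_{\max}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}

\title{Unsplittable Multicommodity Flows in Planar Graphs\\ with Inverse-Ackermann Congestion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been conjectured that a constant factor of extra capacity suffices to make any feasible multicommodity flow in a planar graph integral. We prove this up to an inverse-Ackermann factor. Given a flow $x$ for an undirected planar instance of size $n$, we find in polynomial time one path per demand so that every edge $e$ carries at most $2^{O(\alpha(n))}(x(e)+\dmax)$. Here $\alpha$ is the inverse Ackermann function and $\dmax$ is the largest demand.
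\end{abstract}

\section{Introduction}
A multicommodity flow ships a prescribed demand between each of several source-sink pairs of a capacitated graph. When demands may be split, feasibility is decided by a linear program. An \emph{unsplittable} flow must serve each demand by one path, and it can need more capacity. For instance, a unit-capacity square can carry its two diagonals as unit demands if they are split, while any two single paths for them share an edge. How much extra capacity is ever needed?

With unit demands and capacities, this asks for the integrality gap of \emph{congestion minimization}. The randomized rounding of Raghavan and Thompson~\cite{RT} gives congestion $O(\log n/\log\log n)$ in every graph. In general undirected graphs the problem is hard to approximate within a factor $\Omega(\log\log n/\log\log\log n)$~\cite{ACG}. Planar graphs are expected to behave better. Chekuri, Shepherd and Weibel~\cite{CSW} raise the question of a constant-factor approximation for them, and conjecture that the integer flow-cut gap is always within a constant factor of the fractional one. A constant bound on the fractional gap of planar graphs was announced recently~\cite{OAI}. Given that bound, the planar case of their conjecture says that flows can be rounded with constant congestion.

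Such roundings are known in special cases. Chekuri, Shepherd and Weibel obtained constant congestion for series-parallel graphs and $2^{O(k)}$ for $k$-outerplanar graphs. An additive violation of $O(\dmax)$ was proved for cycles by Schrijver, Seymour and Winkler~\cite{SSW}, and for outerplanar graphs by Alem\'an-Espinosa and Kumar~\cite{AK}, whose constant was later lowered in~\cite{AS}. Further results treat series-parallel graphs with arbitrary demand values~\cite{AKPS}, planar graphs with restricted demand graphs~\cite{AKPS,PS}, and flows whose paths do not cross~\cite{CNPS}. For arbitrary demands in an arbitrary planar graph, we know of no published bound better than $O(\log n/\log\log n)$.

We show that congestion $2^{O(\alpha(n))}$ is achievable in every planar graph. This function grows more slowly than $\log^* n$, and more slowly than any fixed number of iterations of $\log^*$. It is nevertheless unbounded, so the conjectured constant bound remains open.

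The starting point is the method of Alem\'an-Espinosa and Kumar~\cite{AK}. They pin a whole set of demands at once, choose the pinning by rounding an auxiliary instance on a ring, and add capacity on a single face. The cut-condition survives, so the Okamura-Seymour theorem supplies a new flow and the process can continue. In a planar graph the cut-condition does not imply feasibility. It does so, however, for demands on the outer face of what remains after peeling off some layers. We apply the method to all of these nested subgraphs.

\section{Definitions and Preliminaries}
We write $[t]=\{1,\dots,t\}$. Inequalities between functions hold pointwise. All constants hidden by $O(\cdot)$ are absolute.

\subsection{Multicommodity Flows}
An instance consists of a connected undirected graph $G=(V,E)$, possibly with parallel edges, and a multiset $D$ of vertex pairs with values $d:D\to\mathbb R_{>0}$. We put $n=|E|+|D|$. A \emph{flow} is a finite set of walks with nonnegative weights. Its \emph{load} on an edge is the total weight traversing that edge, counted with multiplicity. We use the same letter for a flow and its load. Walks can always be shortened to paths.

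We also describe demands by a \emph{demand function} $\mu$ on unordered vertex pairs, and write $\mu[S]$ for the total demand with exactly one end in $S$. A capacity function $c$ \emph{supports} $\mu$ if some flow of load at most $c$ meets all demands of $\mu$. To \emph{pin} a demand is to replace it by a sequence of demands that form a walk between its ends.

\subsection{The cut-condition}
The cut-condition asks that $c(\delta(S))\ge\mu[S]$ for all $S\subseteq V$. In a connected graph it is enough to check \emph{central} cuts, those with both sides connected. In a plane graph these are the circuits of the dual~\cite{Sch}.

\begin{theorem}[Okamura-Seymour~\cite{OS}]\label{OS}
Suppose that all demands have their ends on one face of a plane graph and the cut-condition holds. Then $c$ supports $\mu$. If moreover $c$ and $\mu$ are integral and every vertex has even degree in $c+\mu$, then there is an integral such flow. These flows can be found in polynomial time.
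\end{theorem}

\subsection{Planar Graphs}\label{planar}
Fix an embedding of $G$. The \emph{height} $h(f)$ of a face is one plus its distance in the dual from the unbounded face. The height of an edge or a vertex is the least height of an incident face. The largest height of a face is $\hmax\le|E|+1$. For $k\ge1$ let
\[
G_k=(V,\{e:h(e)\ge k\}),
\]
and let $b_k$ be the characteristic vector of the edges of height exactly $k$. Thus $G_1=G$ and $\sum_kb_k=1$.

The faces of $G$ of height at most $k$ merge into the unbounded face of $G_k$, and the other faces of $G$ are its bounded faces. A vertex therefore lies on the unbounded face of $G_k$ exactly when its height is at most $k$. We call such a vertex \emph{$k$-outer}. All edges at any other vertex belong to $G_{k+1}$.

Every component of $G_k$ has a closed \emph{boundary walk}. It visits all $k$-outer vertices of the component and uses only edges of height $k$, each at most twice. We order these vertices cyclically by first appearance, and call a nonempty proper set of consecutive ones an \emph{interval}. The boundary walk crosses a central cut at most twice. Hence a central cut that separates some $k$-outer vertices splits them into two intervals.

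\begin{lemma}\label{transfer}
Let $\mu,\nu$ be demand functions on the $k$-outer vertices of a component of $G_k$, and let $a,a'\ge0$. Suppose that $x$ supports $\mu$ in this component and $\nu[I]\le a\mu[I]+a'$ for every interval $I$. Then $ax+a'b_k$ supports $\nu$ in this component.
\end{lemma}
\begin{proof}
A central cut that separates an interval $I$ from the other $k$-outer vertices contains an edge of the boundary walk. Its capacity is thus at least $a\mu[I]+a'$. Apply Theorem~\ref{OS}.
\end{proof}

We need one more known fact, namely that planar graphs have Assouad-Nagata dimension at most two.

\begin{theorem}[\cite{BBE}; see also \cite{Liu}]\label{cover}
There is a constant $\beta$ with the following property. Given a connected planar graph with nonnegative edge lengths and $s>0$, one can compute in polynomial time three families of vertex sets that together cover all vertices, such that any two vertices of one set are at distance at most $\beta s$, and distinct sets of one family are at distance more than $s$.
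\end{theorem}

\subsection{The Ackermann Function}
Let $A_0(j)=j+1$, and let $A_{r+1}(j)$ be the result of applying $A_r$ to $j$ exactly $j+2$ times. Put $\alpha(n)=\min\{r:A_r(0)\ge n\}$. This agrees with the usual definitions up to an additive constant, and $\alpha(n^2)\le\alpha(n)+O(1)$. Let
\[
J_r=\{0,\;A_r(0),\;A_r(A_r(0)),\;\dots\}.
\]
Then $J_0$ contains all nonnegative integers and $J_{r+1}\subseteq J_r$. For $j\in J_{r+1}$, exactly $j+2$ elements of $J_r$ lie in $[j,A_{r+1}(j))$. Throughout, $R=\alpha(|E|+3)$, so that $A_R(0)\ge\hmax+2$.

\section{Our Contributions}
\begin{thm}\label{main}
Let $G$ be planar and let $x$ be a flow that meets all demands. One can compute in polynomial time an unsplittable flow that meets all demands and has load at most $2^{O(\alpha(n))}(x(e)+\dmax)$ on every edge $e$.
\end{thm}

This gives a $2^{O(\alpha(n))}$-approximation for the problem of joining given pairs in a planar graph by paths with the least edge congestion. It also shows that, for planar supply graphs, the integer flow-cut gap exceeds the fractional one by a factor of at most $2^{O(\alpha(n))}$. Combined with the embedding theorem announced in~\cite{OAI} and the duality between embeddings and flow-cut gaps~\cite{LLR}, it shows that the cut-condition for capacities $c$ alone yields an unsplittable flow of load $2^{O(\alpha(n))}(c+\dmax)$. Our proofs do not use~\cite{OAI}.

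Theorem~\ref{main} is obtained by reduction to a special case. A unit demand, together with a unit flow between its ends, is \emph{good of level $k$} if both ends are $k$-outer and the flow lies in $G_k$. It is \emph{good} if this holds for some $k$.

\begin{thm}\label{good}
Suppose that a set of good demands has total load at most $\Lambda$ on every edge, where $\Lambda\ge1$. Then one can compute in polynomial time a path for each demand so that every edge lies on at most $2^{O(R)}\Lambda$ paths.
\end{thm}

\subsection{Overview of Techniques}
Good demands of a single level form an Okamura-Seymour instance. Rounding each level separately costs an additive constant per level on every deeper edge, which is too much. So, as in~\cite{AK}, we pin many demands together by rounding on a ring, and pay the additive cost only on the boundary of one $G_k$. The ring problem we need is not ring loading. It is to round fractional demands to integral ones with almost the same interval cuts (Lemma~\ref{ring}).

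In Section~\ref{sec:main} we make all demands good by moving their ends down to the lowest layer that their flow really needs. Moving terminals and sending flow back along the same route is a device from~\cite{CKS,CSW}. Classifying a demand by where a constant fraction of its flow goes is also known~\cite{CNS}. The new difficulty is that terminals bound for different layers are not interchangeable. We let them travel together for long distances and sort them by pinning at a few layers. The choice of these layers follows the inverse-Ackermann recursion for range queries~\cite{AlS}.

Section~\ref{sec:good} proves Theorem~\ref{good}. Each level passes the inner part of its flow to a higher level, in the pattern of a binary tree, and the multiplicative losses form a convergent product. The flow that is not passed on must be given integral capacities. In the dual, this means rounding many length functions at once. We do so by gluing local solutions over the covers of Theorem~\ref{cover}, in the spirit of Lipschitz extension~\cite{LS}.

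\section{Unsplittable Flows in Planar Graphs}\label{sec:main}
Until Section~\ref{general} we assume that all demands have value one and that $x\le1$. Every pinning in the paper comes from the following lemma. What matters is that the additive term in its upper bound does not depend on $\eta$.

\begin{lemma}\label{ring}
Let $\mu$ be a demand function on $m$ cyclically ordered points and let $0<\eta\le1$. There is an integral demand function $\nu$ such that every interval $I$ satisfies
\[
\mu[I]-34/\eta\;\le\;\nu[I]\;\le\;(1+\eta)\mu[I]+4 .
\]
\end{lemma}
\begin{proof}
Let $\mu'=(1+\eta)\mu$ and $\varepsilon=\eta/4$. We process the points $t=1,\dots,m-1$ in order. After point $t$, for $p\le t$, let $u(p)=\sum_{q>t}\mu'(p,q)$. Let $o(p)$ be the number of unit demands of $\nu$ that have been opened at $p$ and still lack a second end. Put $\Delta=u-o$. We maintain three invariants:
\begin{enumerate}[label=(\roman*),nosep]
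\item $\Delta(J)\le\varepsilon u(J)+4/\varepsilon$ for every set $J\subseteq[t]$ of consecutive integers;
\item $\Delta([p])\le0$ for every $p\le t$;
\item $\Delta([t])>-2$.
\end{enumerate}
On reaching $t$, the values $u(p)$ with $p<t$ can only decrease, and we set $o(t)=\lceil u(t)\rceil$. This preserves (i) and (ii). Then, while (iii) fails, we choose a point $p$ with $o(p)\ge1$, decrease $o(p)$ by one, and add the pair $\{p,t\}$ to $\nu$ unless $p=t$. We must show that $p$ can be chosen so that (i) and (ii) survive.

Let $a\ge0$ be largest with $\Delta([a])>-1$, and let $T=\{a+1,\dots,t\}$. Then $\Delta(T)<-1$, and any $p\in T$ preserves (ii). Call $J$ \emph{critical} if $\Delta(J)>\varepsilon u(J)+4/\varepsilon-1$. Since $\Delta(J)\le u(J)$, a critical set has $u(J)\ge4/\varepsilon$. Any $p$ lying in no critical set preserves (i).

Suppose that critical sets cover all $p\in T$ with $o(p)\ge1$. Take a minimal such cover $J_1,\dots,J_q$, ordered from left to right. By minimality, no point is in three of these sets and only $J_1$ can meet $[a]$. Let $S_1=J_1\setminus[a]$ and $S_i=J_i\setminus J_{i-1}$ for $i\ge2$. These sets are disjoint subsets of $T$, and $J_{i+1}\subseteq S_i\cup S_{i+1}$. Applying (i) to $J_i\setminus S_i$ gives
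\[
\Delta(S_i)>\varepsilon u(S_i)-1 .
\]
Hence $\Delta(S_i)>-1$, and $\Delta(S_i)+\Delta(S_{i+1})>\varepsilon u(J_{i+1})-2>0$. Pairing consecutive terms gives $\sum_i\Delta(S_i)>-1$. The remaining points of $T$ have $o=0$, so $\Delta(T)>-1$, a contradiction. Thus a suitable $p$ exists.

At the end we close all open demands at $m$. After complementing if necessary, an interval has the form $I=\{a+1,\dots,b\}$ with $0\le a<b<m$. Using subscripts for time, we have $\mu'[I]=u_a([a])-u_b([a])+u_b(I)$, and likewise for $\nu$ and $o$. Therefore
\[
\mu'[I]-\nu[I]=\Delta_a([a])+\Delta_b([b])-2\Delta_b([a])=\Delta_a([a])-\Delta_b([b])+2\Delta_b(I).
\]
The middle expression is at least $-4$. The last is at most $2+2\varepsilon\mu'[I]+8/\varepsilon$, because $u_b(I)\le\mu'[I]$. The lemma follows since $(1-2\varepsilon)(1+\eta)\ge1$.
\end{proof}

Our plan is to pin the given demands until all of them are good. A \emph{chain} is a sequence of good demands that forms a walk.

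\begin{thm}\label{pinning}
Given unit demands $D$ and a flow $x\le1$ meeting them, one can compute in polynomial time a set $D'$ of unit demands with flows, and a partition $\{\mathcal W_g\}_{g\in D}$ of $D'$, with the following properties.
\begin{enumerate}[label=\textnormal{(P\arabic*)},nosep]
\item \textnormal{(Goodness)} Every demand of $D'$ is good.
\item \textnormal{(Load)} The total load on every edge is at most $2^{O(R)}$.
\item \textnormal{(Chains)} Each $\mathcal W_g$ is a chain between the ends of $g$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main} for unit demands and $x\le1$]
By (P1) and (P2), Theorem~\ref{good} routes $D'$ on paths with load $2^{O(R)}$. By (P3), the paths of $\mathcal W_g$ concatenate to a walk between the ends of $g$. We shorten it to a path.
\end{proof}

\subsection{Description of the Algorithm}
\subsubsection{Overview}
A \emph{group} has two integer parameters, a \emph{target} $k\ge1$ and a \emph{top} $t\ge k$, and contains a set of tokens. A \emph{token} consists of a start vertex of height at most $t$ and a unit flow from this vertex to the set of $k$-outer vertices. A \emph{descent instance} is a collection of groups, and its load is the total load of all tokens. A \emph{solution} gives each token a chain from its start to some $k$-outer vertex, where $k$ is its target. A token whose start is already $k$-outer receives the empty chain and is not processed further.

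We will often cut a chain at its first $s$-outer vertex. Every demand that is kept then has an end of height more than $s$, and hence level more than $s$. So the flows of the shortened chain lie in $G_s$.

The initial instance is built as follows. For $g\in D$, let $k(g)$ be the largest $k$ such that at least half of the flow of $g$ is on paths contained in $G_k$. More than half of this flow is not contained in $G_{k(g)+1}$, and so visits a $k(g)$-outer vertex. Rescale this part to weight one. Following it from each end of $g$ to the first such vertex gives two tokens with target $k(g)$. We form one group for each target. The load is at most $4$.

The algorithm performs $2R+1$ iterations, each of which replaces the descent instance by a new one. In the last instance every group has top one more than its target, and we solve it directly. We then convert this solution back through the iterations.

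\subsubsection{Description of an Iteration}
We use a simple operation, familiar from~\cite{ST}. Suppose that mass is placed on the $s$-outer vertices, with integral total in each component of $G_s$. To \emph{collect it in $G_s$}, list the mass of each component along the boundary walk and cut the list into consecutive units. The first vertex carrying mass of a unit is its \emph{representative}. We join the mass of each unit to its representative along the boundary walk. Each step of the walk is used by at most one unit, so the load is at most $2b_s$.

Consider a group with target $k$ and top $t$. The iteration chooses integers
\[
t=s_0\ge s_1>\dots>s_{p-1}>s_p=k
\]
and new targets $\tau_1,\dots,\tau_p$ such that
\begin{equation}\label{targets}
s_{i+1}\le\tau_i\le s_i\quad(i<p),\qquad \tau_p=k .
\end{equation}
We call $s_1,\dots,s_{p-1}$ the \emph{stops} of the group. The group is replaced by $p$ new groups. The $i$-th has target $\tau_i$ and top $s_{i-1}$, and we say that it \emph{ends at} $s_i$. For a walk $P$ of a token, let $P(s)$ be the first point at which $P$ visits an $s$-outer vertex. The new groups receive two kinds of tokens.
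\begin{itemize}
\item An old token whose start has height in $(s_i,s_{i-1}]$ goes to group $i$. Each of its walks $P$ is cut at $P(\tau_i)$.
\item For each stop $s_i$, take all walks $P$ of the old tokens that start at height more than $s_i$. Place the weight of $P$ at $P(s_i)$ and collect this mass in $G_{s_i}$. Each unit becomes a \emph{relay} token of group $i+1$, starting at its representative. Its flow follows the boundary walk to the points $P(s_i)$ and continues along $P$ to $P(\tau_{i+1})$.
\end{itemize}

It remains to choose the stops. Each group carries a \emph{label} $j$, and its target is a multiple of $4^j$. Groups with equal label and target are merged, and a top may always be raised. Suppose that all labels lie in $J_r$. The instance is \emph{$r$-long} if each group has $t-k=3\cdot4^{A_r(j)}$, and \emph{$r$-short} if each group has $t-k=12\cdot4^j$. These two notions coincide for $r=0$. With all labels equal to $0$, the initial instance is $R$-long.

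\medskip\noindent\textbf{Phase 1: from $(r+1)$-long to $r$-long, for $r=R-1,\dots,0$.}
Take a group with label $j$ and target $k$. Let $j=j_0<j_1<\dots<j_{j+2}=A_{r+1}(j)$ be consecutive elements of $J_r$. For $1\le q\le j+1$ we place one stop in the \emph{window}
\[
(k+2\cdot4^{j_q},\;k+3\cdot4^{j_q}] .
\]
The new group ending at this stop has label $j_q$. Its target is the multiple of $4^{j_q}$ in $(k+4^{j_q},k+2\cdot4^{j_q}]$. The group ending at $k$ keeps the label $j_0$. Condition~\eqref{targets} holds because $4^{j_q}\ge3\cdot4^{j_{q-1}}$. The new group with label $j_q$ has top at most $k+3\cdot4^{j_{q+1}}$, as required.

\medskip\noindent\textbf{Phase 2: from $r$-short to $(r+1)$-short, for $r=0,\dots,R-1$.}
Take a group with label $j'$ and target $k$, and let $j$ be the largest element of $J_{r+1}$ with $j\le j'$. We place one stop in each window
\[
(k+q4^j,\;k+(q+1)4^j],\qquad 0\le q<12\cdot4^{j'-j}.
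\]
The new group ending at this stop has target $k+q4^j$, so \eqref{targets} holds. All new groups get label $j$, and each has top at most $2\cdot4^j$ above its target.

\medskip\noindent\textbf{Last iteration.}
In an $R$-short instance, a group with label $j\neq0$ has target at least $4^{A_R(0)}>\hmax$, so it can be dropped. In every other group we make each of $k+1,\dots,k+11$ a stop and set $\tau_i=s_i$. Afterwards each top is one more than its target, and we merge groups with equal targets.

\subsection{Proof of Correctness}
\begin{lemma}\label{stops}
In every iteration the stops can be chosen so that each integer is a stop of at most $38$ groups.
\end{lemma}
\begin{proof}
This is clear for the last iteration. In the two phases, spread each stop uniformly over its window. By the integrality of bipartite $b$-matchings, it suffices to show that each integer receives weight at most $38$.

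In Phase 1, fix $j$ and $q$. The windows have length $4^{j_q}$ and are shifted by multiples of $4^j$, so together they put at most $4^{-j}$ on any integer. The total is at most $\sum_{j\ge0}(j+1)4^{-j}<2$.

In Phase 2, each $j\in J_{r+1}$ arises from $j+2$ labels $j'$. For each of these, an integer lies in at most $12$ windows, all of length $4^j$. The total is at most $\sum_{j\ge0}12(j+2)4^{-j}<38$.
\end{proof}

The next lemma is the simultaneous pinning performed at a stop.

\begin{lemma}\label{match}
Let $u_1,\dots,u_q$ and $v_1,\dots,v_q$ be $s$-outer vertices, with repetitions allowed. Suppose that a flow $z$ in $G_s$ sends one unit from each $u_i$ and delivers one unit to each $v_i$. Then the two lists can be perfectly matched by good demands of level $s$ with total load at most $2z+38b_s$.
\end{lemma}
\begin{proof}
We treat each component of $G_s$ separately. Let $\mu$ be the demand function given by the ends of the walks of $z$. Let $\nu$ be given by Lemma~\ref{ring} with $\eta=1$.

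Build an auxiliary plane graph by placing the $s$-outer vertices on a circle in their cyclic order. Give each arc of the circle capacity $17$. Draw each pair as a straight chord whose capacity is its $\nu$-value, with a vertex at every crossing. A cut that separates an interval $I$ from the other vertices on the circle has capacity at least $\nu[I]+34\ge\mu[I]$. By Theorem~\ref{OS}, the auxiliary graph supports $\mu$.

Its capacities are integral, so it also carries an integral single-commodity flow from the $u_i$ to the $v_i$. A path decomposition of this flow defines a perfect matching $\pi$. Each interval $I$ can be cut off by a straight line that meets no vertex, and this cut has capacity exactly $\nu[I]+34$. Hence $\pi[I]\le\nu[I]+34\le2\mu[I]+38$. Now apply Lemma~\ref{transfer} in $G_s$.
\end{proof}

\begin{lemma}\label{iteration}
An iteration turns an instance of load at most $\Lambda$ into one of load at most $\Lambda'=2\Lambda+76$. A solution of the new instance with load at most $\Gamma$ yields a solution of the old one with load at most $3\Gamma+2\Lambda'+O(1)$.
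\end{lemma}
\begin{proof}
By \eqref{targets}, the $i$-th new group uses only the part of a walk $P$ between $P(s_{i-1})$ and $P(s_{i+1})$, where $s_{p+1}=k$. So each step of $P$ is used at most twice. Each stop $s$ adds at most $2b_s$, and the first claim follows from Lemma~\ref{stops}.

For the second claim, fix an old group and a stop $s_i$. Cut the chains of the $i$-th new group at their first $s_i$-outer vertices. From the end of each shortened chain we send one unit of flow in three stages:
\begin{enumerate}[label=(\arabic*),nosep]
\item backwards along the flows of the chain, to the start of its token;
\item forwards along the flow of the token, as far as the points $P(s_i)$;
\item along the boundary walk of $G_{s_i}$, to the representatives.
\end{enumerate}
After stage (2), the mass is distributed exactly like the mass that was collected at $s_i$. So each relay token of group $i+1$ receives one unit. All three stages take place in $G_{s_i}$.

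By Lemma~\ref{match}, good demands match the ends of the shortened chains to the starts of these relay tokens. Their load is at most $42b_{s_i}$ plus twice the load of the chains and tokens of group $i$.

An old token now follows its own shortened chain, then its matching demand, then the shortened chain of the relay token it has reached, and so on. It ends with a chain of group $p$, at a $k$-outer vertex. Each chain and each matching demand is used once. Summing over all groups and stops, and using Lemma~\ref{stops}, gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pinning}]
By Lemma~\ref{iteration}, all $2R+2$ descent instances have load $2^{O(R)}$. Consider the group with target $k$ in the last one. Its tokens start at height $k+1$. Cut each of their walks $P$ at $P(k)$, so that it lies in $G_{k+1}$. Collect the mass at the points $P(k)$ in $G_{k+1}$. The representatives carry some of this mass, so they are $k$-outer. Lemma~\ref{match}, with $s=k+1$, matches the starts to the representatives. Since $\sum_kb_k=1$, this solves the last instance with load $2^{O(R)}$. Applying Lemma~\ref{iteration} $2R+1$ times solves the initial instance with load $2^{O(R)}$.

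For $g\in D$, cut its two chains at their first $k(g)$-outer vertices $u$ and $v$. Add the demand $\{u,v\}$. Its flow runs backwards along the first chain, then along the part of the flow of $g$ contained in $G_{k(g)}$, rescaled by at most $2$, and then along the second chain. This demand is good of level $k(g)$. Together with the two chains it forms $\mathcal W_g$. The total load is at most $2$ plus twice the load of the solution. The running time is discussed in Section~\ref{finish}.
\end{proof}

\subsection{Handling Arbitrary Demands}\label{general}
Let $Q=2^{O(\alpha(n))}$ be the bound obtained above for graphs with at most $n^2$ edges. For unit demands with an arbitrary flow $x$ on paths, replace each edge $e$ by $\lfloor x(e)\rfloor+1$ parallel copies and spread its flow evenly. This gives a routing with load at most $Q(x+1)$.

For general values we group and scale, as in~\cite{KS}. Let $x_i$ be the load of the demands with values in $(2^{-i-1}\dmax,2^{-i}\dmax]$. Rescaled to value one, these demands have load at most $2^{i+1}x_i/\dmax$. Routing them as unit demands and restoring their values gives load at most $Q(2x_i+2^{-i}\dmax)$. The sum over $i\ge0$ is at most $2Q(x+\dmax)$. This proves Theorem~\ref{main}.

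\section{Proof of Theorem~\ref{good}}\label{sec:good}
The proof has three steps. A pass with increasing $k$ creates a set $D_k$ of unit demands on the unbounded face of each $G_k$. Next we give each $D_k$ integral capacities of its own. A pass with decreasing $k$ then routes the sets $D_k$ by Theorem~\ref{OS}. We begin with the tool for the second step.

\subsection{Rounding Many Length Functions}
We write $\dist_y$ for distance under edge lengths $y\ge0$, and $\|\cdot\|$ for the $\ell_1$-norm.

\begin{lemma}\label{split}
There is a constant $C\ge1$ with the following property. Let $y_1,\dots,y_p$ be length functions on a connected planar graph, with $y=\sum_iy_i\le1$. Let $\rho\ge0$, and let $w$ be an integral length function with $\dist_y\le\dist_w+\rho$. Then there are integral length functions $w_1,\dots,w_p$ with
\[
\sum_iw_i\le Cw\qquad\text{and}\qquad\dist_{y_i}\le\dist_{w_i}+C(\rho+p)\quad\text{for all }i.
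\]
\end{lemma}
\begin{proof}
Let $\Delta=\lceil\rho\rceil+p$, and let $s$ be a constant multiple of $\Delta$, fixed below. Apply Theorem~\ref{cover} to each $y_i$ at scale $s$. For $a\in[3]$, let $f_{i,a}(v)$ be the $y_i$-distance from $v$ to the union of the $a$-th family, rounded down (or $0$ if that family is empty). This defines a map $f$ from the vertices to $\mathbb Z^{3p}$. Since $\sum_i\dist_{y_i}\le\dist_y$,
\begin{equation}\label{coarse}
\|f(u)-f(v)\|\le3(\dist_w(u,v)+\Delta).
\end{equation}
We first remove the additive term. We claim that there are a map $g$ to $\mathbb Z^{3p}$ and a constant $c$, independent of $s$, with
\begin{equation}\label{fine}
\|g(v)-f(v)\|\le c\Delta\ \text{ for all vertices }v,\qquad\|g(u)-g(v)\|\le c\,w(uv)\ \text{ for all edges }uv.
\end{equation}

Write $z\in\mathbb Z^{3p}$ as a sum of $\|z\|$ signed unit vectors, sorted by coordinate. For an integer $t\ge0$, let $T_t(z)$ be the sum of the first $t$ terms, or $z$ itself if $t\ge\|z\|$. A unit change of $z$ inserts or deletes one term. Hence
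\begin{equation}\label{trunc}
\|T_t(z)-T_{t'}(z')\|\le2\|z-z'\|+|t-t'|.
\end{equation}

Apply Theorem~\ref{cover} to $w$ at scale $6\Delta$, and enlarge each set by all vertices within $w$-distance $\Delta$. The enlarged sets have diameter $O(\Delta)$, and those of one family are more than $4\Delta$ apart. Every edge with $w(uv)\le\Delta$ has both ends in some set. Fix a vertex $v_U$ in each set $U$.

Start with $g_0=f$. For $a=1,2,3$, if $v$ is within $w$-distance $2\Delta$ of a set $U$ of the $a$-th family, which is then unique, put
\[
g_a(v)=f(v_U)+T_{M_a\dist_w(v,U)}\bigl(g_{a-1}(v)-f(v_U)\bigr).
\]
Otherwise put $g_a(v)=g_{a-1}(v)$. Here $M_a$ is an integer constant such that $\|g_{a-1}(v)-f(v_U)\|\le M_a\Delta$ whenever the displayed formula applies. It exists by \eqref{coarse}, since inductively $\|g_{a-1}-f\|=O(\Delta)$. It follows that $\|g_a-f\|=O(\Delta)$. Moreover, $g_a(v)=g_{a-1}(v)$ unless $v$ is within distance $\Delta$ of a set of the family.

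Let $uv$ be an edge with $w(uv)\le\Delta$. In round $a$, either neither end changes or the formula applies to both ends with the same $U$. By \eqref{trunc},
\[
\|g_a(u)-g_a(v)\|\le2\|g_{a-1}(u)-g_{a-1}(v)\|+M_aw(uv).
\]
In a round in which $u$ and $v$ lie in a common set, the left side is $0$. So $g=g_3$ satisfies \eqref{fine} on these edges. On edges with $w(uv)>\Delta$, it follows from \eqref{coarse} and $\|g-f\|=O(\Delta)$. This proves the claim.

Now let $s=(4c+5)\Delta$ and $w_i'(uv)=\sum_a|g_{i,a}(u)-g_{i,a}(v)|$. Then $\sum_iw'_i\le cw$. Consider a walk of $w'_i$-length at most $\Delta$. Its first vertex lies in a set $U$ of the cover for $y_i$, say in family $a$. By \eqref{fine}, $f_{i,a}\le(2c+1)\Delta$ along the walk. So each of its vertices is within $y_i$-distance $(2c+2)\Delta$ of a set of that family. Since $y_i\le1$ and distinct sets are more than $s$ apart, this set is always $U$. Hence the ends of the walk are at $y_i$-distance $O(\Delta)$.

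A walk of $w'_i$-length $\ell$ splits into at most $\ell/\Delta+1$ such walks, separated by single edges. Thus $\dist_{y_i}\le C'(\dist_{w'_i}+\Delta)$ for an integer constant $C'$. Take $w_i=C'w'_i$.
\end{proof}

\begin{lemma}\label{many}
Let $y_0,\dots,y_N$ be length functions on a connected planar graph, where $N<A_R(0)$. There are integral length functions $w_0,\dots,w_N$ with
\[
\sum_jw_j\le C^R\Bigl(1+\sum_jy_j\Bigr)\qquad\text{and}\qquad\dist_{y_j}\le\dist_{w_j}+(2C)^R(j+2)\quad\text{for all }j.
\]
\end{lemma}
\begin{proof}
Subdivide each edge $e$ into $\lfloor\sum_jy_j(e)\rfloor+1$ equal parts. It then suffices to assume $\sum_jy_j\le1$ and achieve $\sum_jw_j\le C^R$. Put $y_j=0$ for $j>N$.

For $j\in J_r$ with $j<A_R(0)$, let $y^r_j$ be the sum of the $y_i$ with $j\le i<A_r(j)$. For $r=R,\dots,0$ we construct integral functions $w^r_j$ with
\[
\sum_jw^r_j\le C^{R-r}\qquad\text{and}\qquad\dist_{y^r_j}\le\dist_{w^r_j}+(2C)^{R-r}(j+2).
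\]
For $r=R$ the only index is $j=0$, and we take $w^R_0=1$. For $r<R$, each $y^{r+1}_j$ is the sum of $j+2$ functions $y^r_i$, all with $i\ge j$. Apply Lemma~\ref{split} to them with $w=w^{r+1}_j$. The new additive error is at most $C((2C)^{R-r-1}+1)(j+2)\le(2C)^{R-r}(i+2)$. The case $r=0$ is the lemma.
\end{proof}

\subsection{Pinning on Higher Layers}
Let $2^{\val(k)}$ be the largest power of two dividing $k$. Let $\sigma(k)$ be the least integer above $k$ with $\val(\sigma(k))=\val(k)+1$. Put
\[
L_k=2^{\val(k)+2},\qquad\eta_k=2^{-\lfloor\val(k)/2\rfloor}.
\]
Then $\sigma(k)-k\in\{L_k/4,3L_k/4\}$, and each integer has at most two preimages under $\sigma$.

Fix a level for each given demand, and let $x_k$ be the load of those of level $k$. For $k=1,\dots,\hmax$ we define a set $D_k$ of good demands of level $k$, with total load $z_k$. It consists of the given demands of level $k$ and of the sets $D'_j$ with $\sigma(j)=k$, which have been constructed earlier.

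To construct $D'_k$, take the maximal subwalks in $G_{\sigma(k)}$ of the walks of $z_k$. Their ends are $\sigma(k)$-outer, and with their weights they define a demand function $\mu_k$. Apply Lemma~\ref{ring} to $\mu_k$ with $\eta=\eta_k$, in each component of $G_{\sigma(k)}$. Let $D'_k$ be the resulting unit demands. By Lemma~\ref{transfer}, they can be given flows in $G_{\sigma(k)}$ of total load at most $(1+\eta_k)z_k+4b_{\sigma(k)}$. If $\sigma(k)>\hmax$, then $D'_k$ is empty.

\begin{claim}\label{loads}
For every edge $e$ we have $z_k(e)=O(\Lambda)$ for all $k$, and
\[
\sum_{k\,:\,k\le h(e)<k+8L_k}z_k(e)=O(\Lambda).
\]
\end{claim}
\begin{proof}
We have $z_k\le x_k+8b_k+\sum_{j:\sigma(j)=k}(1+\eta_j)z_j$. Along an orbit $j,\sigma(j),\sigma^2(j),\dots$ the valuation rises by one at each step. So the product of the factors $1+\eta$ along an orbit is bounded by a constant. It follows that $z_k$ is at most a constant times the sum of $x_j+8b_j$ over those $j$ whose orbit contains $k$. Also $\sum_j(x_j+8b_j)\le\Lambda+8$, which gives the first bound.

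For the second, note that $\sigma^6(k)-\sigma^5(k)\ge L_{\sigma^5(k)}/4=8L_k$. Hence each orbit contains at most six indices of the sum.
\end{proof}

\subsection{Integral Capacities}
Choose an integer $K=2^{O(R)}\Lambda$ that is at least $34$, at least every $z_k(e)$, and at least $3(2C)^R$. For $\theta=2^i$ put $\rho_\theta=K2^{\lceil i/2\rceil}$, so that $\rho_\theta\ge(2C)^R(i+2)$. For each $k\le\hmax$ and each $\theta\in\{4,8,\dots,L_k\}$, define the \emph{zone}
\[
Z_{k,\theta}=\{e:\ \theta/4\le h(e)-k<8\theta\}.
\]
We regard functions on $E$ as lengths in the dual graph. Let $y_{k,\theta}$ equal $z_k+20\rho_\theta/\theta$ on $Z_{k,\theta}$ and $0$ elsewhere.

Since $\theta\le L_k$, the number $4k/\theta$ is an integer. We split the pairs $(k,\theta)$ into $32$ classes by its residue modulo $32$. Within one class, the zones with equal $\theta$ are disjoint. For each class, let $y_i$ be the sum of its functions $y_{k,2^i}$, and apply Lemma~\ref{many} in the dual. This is allowed because $i\le\log_2\hmax+2<A_R(0)$. For $\theta=2^i$, let $w_{k,\theta}$ be the restriction of the resulting $w_i$ to $Z_{k,\theta}$. Finally, put
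\[
c_k=4\sum_\theta w_{k,\theta}+2K(b_k+b_{k+1}+b_{k+2}+b_{k+3}).
\]
These are even integers, and they vanish outside $G_k$.

An edge lies in at most five zones for each $k$, and in at most $32$ for each $\theta$. By Claim~\ref{loads} and $\sum_\theta\rho_\theta/\theta=O(K)$, the sum of all $y_{k,\theta}$ is $O(K)$. Lemma~\ref{many} therefore gives
\begin{equation}\label{total}
\sum_kc_k\le2^{O(R)}\Lambda .
\end{equation}

For the next two claims we fix $k$ and call $h(f)-k$ the \emph{depth} of a face $f$. Depth changes by at most one in each step of a dual walk.

\begin{claim}\label{segment}
Let $\theta\in\{4,8,\dots,L_k\}$, and let $\gamma$ be a dual walk whose faces have depths in $[\theta/2,4\theta]$.
\begin{enumerate}[label=(\alph*),nosep]
\item If the depths of its ends differ by at least $\theta/2$, then $w_{k,\theta}(\gamma)\ge9\rho_\theta$.
\item Some dual walk $\gamma'$ with the same ends visits only faces of positive depth and satisfies $z_k(\gamma')\le3w_{k,\theta}(\gamma)+2\rho_\theta$.
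\end{enumerate}
\end{claim}
\begin{proof}
Let $\theta=2^i$, and let $y_i,w_i$ be the functions of the class of $(k,\theta)$. Then $\dist_{y_i}\le\dist_{w_i}+\rho_\theta$. Also $w_i=w_{k,\theta}$ on $\gamma$, since $\gamma$ lies in the zone.

In (a), every walk between the ends of $\gamma$ uses at least $\theta/2$ edges of the zone. Their $y_i$-distance is thus at least $10\rho_\theta$, which gives the bound.

For (b), split $\gamma$ greedily into $q+1$ subwalks of $w_i$-length at most $\rho_\theta$, separated by $q\le w_i(\gamma)/\rho_\theta$ single edges. Replace each subwalk by a $y_i$-shortest path, which has length at most $2\rho_\theta$. To leave the zone, this path would first have to use $\theta/4$ edges of the zone, of total length at least $5\rho_\theta$. So it stays in the zone, where depths are positive and $y_i\ge z_k$. Each separating edge has $z_k\le K\le\rho_\theta$. The new walk has $z_k$-length at most $(3q+2)\rho_\theta$.
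\end{proof}

\begin{claim}\label{supports}
Let $p$ be the load of any routing of $D'_k$ in $G_{\sigma(k)}$. Then $c_k+p$ satisfies the cut-condition for $D_k$ in $G_k$.
\end{claim}
\begin{proof}
Take a central cut of a component of $G_k$ that separates some $k$-outer vertices. It corresponds to a dual walk $\gamma$ whose two ends have depth $0$ and whose other faces are distinct and have positive depth. Write $L=L_k$.

An \emph{excursion} is a subwalk of $\gamma$ that starts and ends at height $\sigma(k)$, is higher in between, and reaches depth $2L$. Removing all excursions leaves subwalks with depths below $2L$. We cut each of these into \emph{segments}, from its beginning to its end, as follows.
\begin{itemize}[nosep]
\item If the current face has depth at most $3$, the next segment is a single edge. On this edge $z_k\le K\le c_k$.
\item Otherwise, let $\theta$ be the power of two such that the depth lies in $[\theta,2\theta)$. Then $4\le\theta\le L$. The segment continues until the depth is $\theta/2$ or $4\theta$, in which case it is \emph{complete}, or until the subwalk ends.
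\end{itemize}
Since $\gamma$ ends at depth $0$, each incomplete segment is immediately followed by an excursion.

Replace each segment $\gamma_0$ of the second kind by the walk $\gamma_0'$ of Claim~\ref{segment}(b), and call the resulting walk $\tilde\gamma$. If $\gamma_0$ is complete, Claim~\ref{segment}(a) gives $z_k(\gamma_0')\le4w_{k,\theta}(\gamma_0)\le c_k(\gamma_0)$. If it is incomplete, we have $z_k(\gamma_0')\le c_k(\gamma_0)+2\rho_L$.

A segment and its replacement form a closed curve that avoids the unbounded face of $G_k$. Any walk between $k$-outer vertices crosses this curve an even number of times. Hence every flow walk $P$ of a demand separated by our cut crosses $\tilde\gamma$ an odd number of times. So either $P$ crosses $\tilde\gamma$ outside the excursions, or it crosses some excursion $\xi$ an odd number of times. The edges of $\xi$ form a central cut $\delta(S_\xi)$ of a component of $G_{\sigma(k)}$. In the second case, this cut separates the ends of a maximal subwalk of $P$ in $G_{\sigma(k)}$. The demand across our cut is therefore at most
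\[
\sum_{\text{segments }\gamma_0}c_k(\gamma_0)+\sum_{\text{excursions }\xi}\bigl(2\rho_L+\mu_k[S_\xi]\bigr).
\]

By Lemma~\ref{ring}, at least $\mu_k[S_\xi]-34/\eta_k$ demands of $D'_k$ are separated by $\xi$. As $34/\eta_k\le\rho_L$, we get $\mu_k[S_\xi]\le p(\xi)+\rho_L$. Finally, $\xi$ starts at depth less than $L$, so it contains a subwalk from depth $L$ to depth $2L$ with all depths in $[L,2L]$. Claim~\ref{segment}(a) gives $c_k(\xi)\ge3\rho_L$. The displayed sum is thus at most $c_k(\gamma)+p(\gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{good}}\label{finish}
We route $D_k$ integrally in $G_k$, for $k=\hmax,\dots,1$. When we reach $k$, the demands of $D'_k$ have already been routed in $G_{\sigma(k)}$ as part of $D_{\sigma(k)}$. Let $p_k$ be the load of their paths.

In a component of $G_s$, any even set of $s$-outer vertices is the set of odd-degree vertices of some edge set contained in the boundary walk. We use this twice. The vertices of odd degree in $p_k$ are $\sigma(k)$-outer, and each component of $G_{\sigma(k)}$ contains an even number of them. Likewise, each component of $G_k$ contains an even number of vertices of odd degree in $D_k$. Since $c_k$ is even, adding at most $b_{\sigma(k)}+b_k$ to $c_k+p_k$ meets the parity condition of Theorem~\ref{OS}. By Claim~\ref{supports}, we obtain an integral routing of $D_k$.

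Let $q_k$ be the load of the paths of the given demands of level $k$. We have shown that
\[
q_k+\sum_{j:\sigma(j)=k}p_j\;\le\;c_k+p_k+b_k+b_{\sigma(k)} .
\]
When we sum over $k$, the terms $p_k$ cancel. By \eqref{total},
\[
\sum_kq_k\le\sum_kc_k+3\le2^{O(R)}\Lambda ,
\]
which is the bound of Theorem~\ref{good}.

It remains to check the running time, here and in Section~\ref{sec:main}. All loads are polynomially bounded. Every nontrivial token or demand contributes at least one to the sum of the loads, so there are polynomially many of them. The flow of each can be kept on at most $|E|$ paths. Windows above $\hmax$ and identically zero length functions can be ignored, so large values of $A_r$ are never computed. Each step is a greedy procedure, a matching, flow or shortest-path computation, or a call to Theorem~\ref{OS} or Theorem~\ref{cover}. To keep encoding lengths polynomial, we round the capacities in each use of Lemma~\ref{transfer} up to multiples of a sufficiently small inverse polynomial. This adds at most one to the load bounds. \qed

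\section{Conclusion}
Fractional and unsplittable multicommodity flows in undirected planar graphs are within a factor $2^{O(\alpha(n))}$ of each other, up to an additive $\dmax$. We have not proved that a constant factor suffices. The dependence on $n$ enters in two places: the $2R+1$ iterations of Section~\ref{sec:main} and the $R$ rounds of Lemma~\ref{many}. Constant bounds in Theorem~\ref{pinning} and Lemma~\ref{many} would give a constant in Theorem~\ref{main}. It would also be interesting to treat graphs excluding a fixed minor, where the Okamura-Seymour theorem is no longer available.

\end{document}
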